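\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Th}{Th}

\title{Complex cobordism and the homology theories invariant under
$K$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $K$-equivalent compact complex manifolds, for instance
birational Calabi--Yau manifolds, define equivalent modules over the
complex cobordism spectrum after localization at any prime. Thus they
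have isomorphic complex bordism groups, topological $K$-groups and
Morava $K$-theories. This was known for the ordinary cohomology of
projective manifolds. We prove also the converse: a connective
multiplicative homology theory which is invariant under the classical
flops of projective manifolds is complex orientable.
\end{abstract}

\maketitle

\section*{Introduction}

Two compact complex manifolds are $K$-equivalent if they have a common
modification on which their canonical divisors agree. The basic
examples are the smooth minimal models in a given birational class.
Such manifolds need not be homotopy equivalent, and it is a
long-standing problem to decide how much of their topology they share.

Batyrev \cite{Ba} showed by $p$-adic integration that birational
Calabi--Yau manifolds have the same Betti numbers, and Wang \cite{W1}
extended this to $K$-equivalent projective manifolds. The motivic
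integration of Kontsevich and of Denef and Loeser \cite{DL} gives the
equality of the Hodge numbers. Torsion was treated later. McLean
\cite{McL} obtained the invariance of the integral cohomology groups
in the Calabi--Yau case from Floer theory, and Satriano and Sundbo
\cite{SS} have recently proved it for all $K$-equivalent projective
manifolds.

For characteristic numbers the answer is complete. Call a flop
\emph{classical} if it is locally the product of a manifold with the
flop between the two small resolutions of a threefold node. By Totaro
\cite{To}, the rational Chern numbers which classical flops preserve
are those given by the complex elliptic genus. By Borisov and Libgober
\cite{BL} and Wang \cite{W2}, these are preserved by every
$K$-equivalence.

In this paper we answer the corresponding question for generalized
homology theories. Ring spectra and module spectra are understood up
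to homotopy, and ring spectra are associative and commutative. We
write $X_+$ for the suspension spectrum of $X$ with a disjoint base
point.

\begin{mainthm}
Let $p$ be a prime and $E$ a connective $p$-local ring spectrum. The
following conditions are equivalent.
\begin{enumerate}
\item $E$ is complex orientable.
\item For all $K$-equivalent compact complex manifolds $X$ and $Y$,
  the $E$-module spectra $E\wedge X_+$ and $E\wedge Y_+$ are
  equivalent.
\item For all projective manifolds $X$ and $Y$ related by a classical
  flop, the graded $E_*$-modules $E_*(X)$ and $E_*(Y)$ are isomorphic.
\end{enumerate}
\end{mainthm}

The implication (2)$\Rightarrow$(3) is clear. The implication
(1)$\Rightarrow$(2) does not use connectivity (corollary
\ref{cor-oriented}), and (3)$\Rightarrow$(1) does not use
localization (theorem \ref{converse}). When $p$ is odd, it is enough
to test (3) on Calabi--Yau manifolds (corollary \ref{cor-CY}).

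In particular $K$-equivalent manifolds have isomorphic complex bordism
groups and isomorphic topological $K$-groups, without any
localization. As far as we know, this is new already for birational
Calabi--Yau manifolds. It is not a formal consequence of
\cite{McL,SS}, because in the presence of torsion the cohomology
groups determine neither the differentials nor the extensions in the
Atiyah--Hirzebruch spectral sequence. Nor does it come from a map of
spectra: for every prime $p$, there is a flop which changes the action
of the Steenrod algebra mod $p$ (example \ref{steenrod}).

The proof of the invariance combines two known devices. The first is
the stringy invariant of a normal crossing divisor \cite{Ba2}, whose
independence of the model can be checked one blow-up at a time thanks
to the weak factorization theorem \cite{AKMW,Wl}; see \cite{BL,FZ} for
arguments of this kind. The second is to let an additive invariant
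take its values in a Grothendieck group for direct sums, and to
recover objects from their classes by the Krull--Schmidt theorem.
Ekedahl \cite{Ek} did this with finitely generated abelian groups, and
we do it with $p$-adic cobordism correspondences. The converse rests
on a different observation. The two small resolutions of a
determinantal hypersurface are ample complete intersections in two
projective bundles, so that in low degrees a flop can turn a trivial
sphere bundle into a twisted one.

In section \ref{sec1} we give conditions under which an invariant of
compact complex manifolds is preserved by $K$-equivalence. In section
\ref{sec2} we construct such an invariant from complex cobordism and
derive the consequences. Section \ref{sec3} is devoted to the converse
and to examples.

\section{$K$-equivalence and additive invariants}\label{sec1}

\subsection{$K$-equivalence and factorization}

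If $f:W\to X$ is a modification of compact complex manifolds, that is
a holomorphic bimeromorphic map, we denote by $K_{W/X}$ the effective
divisor defined by its jacobian determinant.

\begin{defi}
Two connected compact complex manifolds $X$ and $Y$ are
\emph{$K$-equivalent} if there exist a compact complex manifold $W$
and modifications $f:W\to X$ and $g:W\to Y$ with $K_{W/X}=K_{W/Y}$.
\end{defi}

\begin{rmk}\label{indep}
The equality $K_{V/X}=K_{V/Y}$ then holds for every compact manifold
$V$ with modifications to $X$ and $Y$ which induce the same
bimeromorphic map $g\circ f^{-1}$. This follows from the chain rule,
applied on a manifold dominating both $V$ and $W$.
\end{rmk}

We use the following two theorems.

\begin{itemize}
\item (Resolution, \cite{Hi,BM}.) Let $A$ be a nowhere dense closed
  analytic subset of a compact complex manifold. There is a finite
  sequence of blow-ups after which the preimage of $A$ is a simple
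  normal crossing divisor. The centers are smooth, lie over $A$, and
  have normal crossings with the exceptional divisor of the preceding
  blow-ups.
\item (Weak factorization, \cite[Theorem 0.3.1]{AKMW}; see also
  \cite{Wl,AT}.) Let $X'\dashrightarrow Y'$ be a bimeromorphic map of
  compact complex manifolds, which is an isomorphism on an open set
  $U$ whose complements in $X'$ and in $Y'$ are simple normal crossing
  divisors. It factors through compact manifolds
  $X'=V_0,\dots,V_l=Y'$ containing $U$, with the following properties.
  Each $V_k\setminus U$ is a simple normal crossing divisor. Each step
  is a blow-up, or the inverse of a blow-up, whose center is smooth,
  lies in this divisor and has normal crossings with it. For some
  $k_0$, the map $V_k\dashrightarrow X'$ is holomorphic when
  $k\le k_0$, and $V_k\dashrightarrow Y'$ is holomorphic when
  $k\ge k_0$.
\end{itemize}

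\subsection{Invariants which satisfy the blow-up formula}

Let $u$ be an indeterminate. Put $[m]=1+u+\dots+u^{m-1}$ for $m\ge1$,
and $[0]=0$. In the next statement manifolds may be empty or
disconnected.

\begin{prop}\label{additive}
Let $\cG$ be a torsion-free $\Z[u]$-module. Let $\chi$ be a map from
isomorphism classes of compact complex manifolds to $\cG$ such that
\begin{description}
\item[A1] $\chi(V\sqcup V')=\chi(V)+\chi(V')$;
\item[A2] $\chi(\PP(N))=[c]\,\chi(Z)$ for a holomorphic vector bundle
  $N$ of rank $c\ge1$ on $Z$;
\item[A3] $\chi(\widetilde V)=\chi(V)+([c]-1)\chi(Z)$ for the blow-up
  $\widetilde V$ of $V$ along a closed submanifold $Z$ of codimension
  $c\ge1$.
\end{description}
If $X$ and $Y$ are $K$-equivalent, then $\chi(X)=\chi(Y)$.
\end{prop}

For projective manifolds this is a form of the change of variables
formula. We give the direct argument, since it requires no
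algebraicity.

Let $\Delta=\sum a_iD_i$, with $a_i\ge0$, be a divisor on $V$ such
that $\bigcup D_i$ has simple normal crossings. Put
$D_I=\bigcap_{i\in I}D_i$, with $D_\varnothing=V$, and
$w_i=1/[a_i+1]$. Define
$$S(V,\Delta)=\sum_I\chi(D_I)\prod_{i\in I}(w_i-1)\ \in\
\cG\otimes_{\Z[u]}\Q(u).$$
A component with $a_i=0$ has $w_i=1$, so it may be added or removed
without changing the sum.

\begin{lemma}\label{oneblowup}
Let $\pi:\widetilde V\to V$ be the blow-up along a connected closed
submanifold $Z$ which has normal crossings with $\bigcup D_i$. Then
$$S(\widetilde V,\pi^*\Delta+K_{\widetilde V/V})=S(V,\Delta).$$
\end{lemma}

\begin{proof}
Let $c$ be the codimension of $Z$. Let $I_0$ be the set of indices $i$
with $Z\subset D_i$, and put $s=|I_0|\le c$. The new divisor has
coefficient $a_i$ on the strict transform $\widetilde D_i$, and
coefficient
$$a=c-1+\sum_{i\in I_0}a_i$$
on the exceptional divisor $D$. Put $w=1/[a+1]$.

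Fix a set of indices $J$ disjoint from $I_0$, and put $Z_J=Z\cap D_J$.
For $I\subset I_0$, the manifold $Z_J$ has codimension $c-|I|$ in
$D_{I\cup J}$. The intersection $\widetilde D_{I\cup J}$ of the strict
transforms is the blow-up of $D_{I\cup J}$ along $Z_J$, and it meets
$D$ in the projectivized normal bundle. When $|I|=c$, this means that
the components forming $Z_J$ are removed and that the intersection
with $D$ is empty. In all cases, A1, A2 and A3 give
\begin{align*}
\chi(\widetilde D_{I\cup J})
  &=\chi(D_{I\cup J})+([c-|I|]-1)\,\chi(Z_J),\\
\chi(\widetilde D_{I\cup J}\cap D)&=[c-|I|]\,\chi(Z_J).
\end{align*}
Hence the difference between the two sides of the lemma is
$$C\cdot\sum_J\chi(Z_J)\prod_{j\in J}(w_j-1),\qquad
C=w\sum_{I\subset I_0}[c-|I|]\prod_{i\in I}(w_i-1)
  -\prod_{i\in I_0}w_i.$$
Now $u-1+w_i=u^{a_i+1}w_i$, and therefore
\begin{align*}
(u-1)\sum_{I\subset I_0}[c-|I|]\prod_{i\in I}(w_i-1)
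 &=u^{c-s}\prod_{i\in I_0}(u-1+w_i)-\prod_{i\in I_0}w_i\\
 &=(u^{a+1}-1)\prod_{i\in I_0}w_i.
\end{align*}
Since $w=(u-1)/(u^{a+1}-1)$, we obtain $C=0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{additive}]
The map $g\circ f^{-1}$ is an isomorphism on a dense open set $U$
whose complements in $X$ and in $Y$ are analytic. Resolve these two
complements, obtaining $X'\to X$ and $Y'\to Y$, and apply weak
factorization to $X'\dashrightarrow Y'$. This gives a chain of
blow-ups and blow-downs from $X$ to $Y$. Two consecutive manifolds of
the chain map holomorphically either both to $X$ or both to $Y$.

Equip a manifold $V$ of the chain with $\Delta_V=K_{V/X}$ if it maps
to $X$, and with $\Delta_V=K_{V/Y}$ if it maps to $Y$. By remark
\ref{indep} there is no ambiguity. The support of $\Delta_V$ is
exceptional, so it is a simple normal crossing divisor, and it has
normal crossings with the centers lying in $V$. For each blow-up
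$\pi:\widetilde V\to V$ of the chain we have
$\Delta_{\widetilde V}=\pi^*\Delta_V+K_{\widetilde V/V}$. Applying
lemma \ref{oneblowup} to the components of each center in turn, we see
that $S(V,\Delta_V)$ is constant along the chain. Its values at the
two ends are $\chi(X)$ and $\chi(Y)$. Finally $\cG$ injects into
$\cG\otimes_{\Z[u]}\Q(u)$, being torsion-free.
\end{proof}

\section{Invariance of complex cobordism}\label{sec2}

\subsection{Cobordism correspondences}

We refer to \cite{Ad} for the facts about spectra used below. Let $MU$
be the complex cobordism spectrum.

\begin{defi}
The objects of the category $\cC$ are the finite spectra, and
$$\cC(A,B)=[A,MU\wedge B].$$
The composite of $\phi\in\cC(A,B)$ and $\psi\in\cC(B,C)$ is
$$A\xrightarrow{\ \phi\ }MU\wedge B
\xrightarrow{1\wedge\psi}MU\wedge MU\wedge C
\longrightarrow MU\wedge C.$$
\end{defi}

This category is additive, the direct sum being the wedge. Its groups
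of morphisms are finitely generated, because each $\pi_kMU$ is.

If $E$ is an $MU$-module spectrum, a morphism $\phi\in\cC(A,B)$
induces a map
$$E\wedge A\longrightarrow E\wedge MU\wedge B
\longrightarrow E\wedge B.$$
This defines an additive functor on $\cC$. The maps obtained are
$E$-linear when the module structure comes from a map of ring spectra
$MU\to E$. In the same way $A\mapsto E^*(A)$ is a contravariant
additive functor on $\cC$. Through the Thom class, all this applies to
ordinary homology and cohomology.

The main result of this section is the following.

\begin{thm}\label{invariance}
Let $X$ and $Y$ be $K$-equivalent compact complex manifolds, and let
$\mathcal P$ be a finite set of primes. There exists
$\phi\in\cC(X_+,Y_+)$ which is invertible in $\cC\otimes\Z_{(p)}$ for
every $p\in\mathcal P$.
\end{thm}

We first list what follows from it. Recall that a complex orientation
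of a ring spectrum $E$ determines a map of ring spectra $MU\to E$
\cite[Part II, Lemma 4.6]{Ad}.

\begin{cor}\label{cor-oriented}
Let $X$ and $Y$ be $K$-equivalent, and let $E$ be a $p$-local complex
orientable ring spectrum. Then $E\wedge X_+\simeq E\wedge Y_+$ as
$E$-module spectra. This applies to $MU_{(p)}$, to the Brown--Peterson
spectrum and to Morava $E$-theory.
\end{cor}

\begin{proof}
Since $E$ is $p$-local, the functor $A\mapsto E\wedge A$ extends to
$\cC\otimes\Z_{(p)}$.
\end{proof}

\begin{cor}\label{cor-groups}
Let $X$ and $Y$ be $K$-equivalent.
\begin{enumerate}
\item Let $E$ be an $MU$-module spectrum whose homotopy groups are
  finitely generated. Then $E_k(X)\cong E_k(Y)$ and
  $E^k(X)\cong E^k(Y)$ for all $k$. This applies to complex cobordism,
  to connective and periodic complex $K$-theory, and to the Morava
  $K$-theories.
\item The maps $MU_k(X)\to H_k(X;\Z)$ and $MU_k(Y)\to H_k(Y;\Z)$ have
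  isomorphic cokernels.
\item For every prime $p$, there is a graded isomorphism between
  $H^*(X;\F_p)$ and $H^*(Y;\F_p)$ which commutes with all the Milnor
  operations $Q_0,Q_1,\dots$
\end{enumerate}
\end{cor}

\begin{proof}
The groups in (1) and (2) are the values of additive functors on
$\cC$. So they become isomorphic after localization at each prime.
They are finitely generated, hence isomorphic.

For (3), let $t\in H^0(MU;\F_p)$ be the Thom class. The isomorphism
given by theorem \ref{invariance} sends $b\in H^*(Y;\F_p)$ to the
pull-back of $t\times b$ by the map of spectra
$\phi:X_+\to MU\wedge Y_+$. The operation $Q_i$ is a derivation of odd
degree, and $H^*(MU;\F_p)$ is concentrated in even degrees. Therefore
$Q_i(t\times b)=t\times Q_ib$.
\end{proof}

\begin{rmk}
The morphism $\phi$ depends on $\mathcal P$. We do not know whether a
single $\phi$ can serve for all primes, that is, whether
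$MU\wedge X_+$ and $MU\wedge Y_+$ are always equivalent modules before
localization.
\end{rmk}

\subsection{Projective bundles and blow-ups}

\begin{lemma}\label{detect}
If $\phi\in\cC(A,B)$ induces an isomorphism in homology with
coefficients in $\F_p$, then $\phi$ is invertible in
$\cC\otimes\Z_{(p)}$. If this holds for every prime $p$, then $\phi$
is invertible in $\cC$.
\end{lemma}

\begin{proof}
Let $\Phi:MU\wedge A\to MU\wedge B$ be the induced map, and let
$R=H_*(MU;\F_p)$, a connected graded algebra. In homology, $\Phi$
gives a map of free $R$-modules
$$R\otimes H_*(A;\F_p)\longrightarrow R\otimes H_*(B;\F_p).$$
Its reduction modulo $R_{>0}$ is the map induced by $\phi$, so it is
an isomorphism. The cofiber of $\Phi$ is bounded below and of finite
type, and has no homology mod $p$. Its localization at $p$ is
therefore trivial. It follows that $\cC(C,A)\to\cC(C,B)$ is bijective
after localization at $p$, for every finite spectrum $C$. Both
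assertions now follow from Yoneda's lemma.
\end{proof}

\begin{prop}\label{splitting}
With the notation of A2 and A3, there are isomorphisms in $\cC$
$$\PP(N)_+\cong\bigvee_{i=0}^{c-1}\Sigma^{2i}Z_+,\qquad
\widetilde V_+\cong V_+\vee\bigvee_{i=1}^{c-1}\Sigma^{2i}Z_+.$$
\end{prop}

\begin{proof}
Let $\rho:D=\PP(N)\to Z$ be the projection, and let $\xi\in MU^2(D)$
be the first Chern class of the tautological line bundle $L$. We use
the same letter for its image in cohomology. The composite
$$D_+\longrightarrow D_+\wedge D_+
\xrightarrow{\xi^i\wedge\rho}\Sigma^{2i}MU\wedge Z_+$$
is a morphism $\rho_i:D_+\to\Sigma^{2i}Z_+$ of $\cC$. In cohomology it
induces $\beta\mapsto\xi^i\rho^*\beta$. By the Leray--Hirsch theorem
and lemma \ref{detect}, $(\rho_0,\dots,\rho_{c-1})$ is an isomorphism.

Now let $\pi:\widetilde V\to V$ be the blow-up, $N$ the normal bundle
of $Z$, and $j:D\to\widetilde V$ the inclusion of the exceptional
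divisor, whose normal bundle is $L$. The collapse map
$\widetilde V_+\to\Th(L)$ and the Thom class of $L$ define a morphism
$\widetilde V_+\to\Sigma^2D_+$ of $\cC$, which induces the Gysin map
$j_*$ in cohomology. Compose it with $\rho_0,\dots,\rho_{c-2}$ and add
$\pi$ as a first component. We get a morphism
$$\widetilde V_+\longrightarrow
V_+\vee\bigvee_{i=1}^{c-1}\Sigma^{2i}Z_+,$$
which acts on cohomology mod $p$ by
\begin{equation}\label{blowupmap}
(\alpha,\beta_1,\dots,\beta_{c-1})\longmapsto
\pi^*\alpha+\sum_{i=1}^{c-1}j_*(\xi^{i-1}\rho^*\beta_i).
\end{equation}
Let us recall why this map is bijective. The map $\pi^*$ is injective
since $\pi$ has degree one, and $\rho^*$ is injective too. Moreover
$H^*(V,Z)\cong H^*(\widetilde V,D)$. Comparing the exact sequences of
the two pairs, we see that $j^*$ identifies the cokernel of $\pi^*$
with the cokernel of $\rho^*$, which is
$\bigoplus_{i=1}^{c-1}\xi^i\rho^*H^*(Z)$. As
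$j^*j_*(\xi^{i-1}\rho^*\beta)=\xi^i\rho^*\beta$, the map
\eqref{blowupmap} is bijective. We conclude by lemma \ref{detect}.
\end{proof}

\subsection{The Grothendieck group and the proof of theorem
\ref{invariance}}

Fix a prime $p$. Let $\cC_p$ be the category obtained from $\cC$ by
tensoring the groups of morphisms with the ring $\Z_p$ of $p$-adic
integers, and then adjoining the images of idempotents.

The endomorphism rings of $\cC_p$ are finitely generated as
$\Z_p$-modules, hence semiperfect. So $\cC_p$ is a Krull--Schmidt
category \cite[Corollary 4.4]{Kr}: each object is a finite direct sum
of indecomposable objects, unique up to order and isomorphism. Let
$\cG_p$ be its Grothendieck group with respect to direct sums. It is
the free abelian group on the isomorphism classes of indecomposable
objects, and two objects with the same class in $\cG_p$ are
isomorphic. We let $u$ act on $\cG_p$ by the autoequivalence
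$\Sigma^2$.

\begin{lemma}\label{free}
The group $\cG_p$ is a free $\Z[u,u^{-1}]$-module.
\end{lemma}

\begin{proof}
The powers of $u$ permute the basis of indecomposable objects, and we
must show that they do so freely. Suppose that $N\cong\Sigma^{2k}N$
with $k\ne0$, where $N$ is a direct summand of a finite spectrum $A$
in $\cC_p$. Consider the functor $C\mapsto\cC_p(C,N)$ on the homotopy
category of finite spectra. It is a direct summand of
$C\mapsto[C,MU\wedge A]\otimes\Z_p$. Since $\Z_p$ is flat over $\Z$,
it sends cofiber sequences to exact sequences.

This functor vanishes on the sphere $S^i$ for $i\ll0$, because
$MU\wedge A$ is bounded below. By periodicity it vanishes on all
spheres, and hence on all finite spectra. Taking $C=A$ gives $N=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{invariance}]
Let $\chi(V)$ be the class of $V_+$ in $\cG_p$. Property A1 is clear,
and A2 and A3 follow from proposition \ref{splitting}. By lemma
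\ref{free} we may apply proposition \ref{additive}, which gives
$\chi(X)=\chi(Y)$. So there is an isomorphism
$$\phi_p\in\cC(X_+,Y_+)\otimes\Z_p.$$

The group $\cC(X_+,Y_+)$ and its tensor product with $\Z_p$ have the
same reduction modulo $p$. By the Chinese remainder theorem, there is
$\phi\in\cC(X_+,Y_+)$ congruent to $\phi_p$ modulo $p$ for every
$p\in\mathcal P$. Homology with coefficients in $\F_p$ is a functor on
$\cC\otimes\F_p$, where $\phi$ is invertible. Thus $\phi$ induces an
isomorphism in homology mod $p$ for $p\in\mathcal P$, and lemma
\ref{detect} completes the proof.
\end{proof}

\section{Flops and complex orientations}\label{sec3}

Chern classes and Thom classes entered the previous section through
proposition \ref{splitting}. We now show that they cannot be dispensed
with.

\begin{thm}\label{converse}
Let $E$ be a connective ring spectrum. Assume that $E_*(X)$ and
$E_*(Y)$ are isomorphic graded $E_*$-modules whenever $X$ and $Y$ are
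projective manifolds related by a classical flop. Then $E$ is complex
orientable.
\end{thm}

The orientation will be built one cell at a time, with one flop for
each cell of $\PP^\infty$.

\subsection{Determinantal flops}\label{flops}

Fix integers $r,e,d\ge1$. Put
$$A=\PP^r\times(\PP^1)^{r+4},\qquad
M_0=\cO_A(e,1,\dots,1),\qquad M_1=\cO_A(e+d,1,\dots,1),$$
and choose general sections $a_{ij}\in H^0(A,M_i)$ for
$i,j\in\{0,1\}$. Let $P\to A$ be the bundle of lines in
$M_0^{-1}\oplus M_1^{-1}$. We define
\begin{align*}
X&=\{(x,[z_0:z_1])\in A\times\PP^1:\
   a_{i0}(x)z_0+a_{i1}(x)z_1=0\ \text{ for } i=0,1\},\\
Y&=\{(x,[v_0:v_1])\in P:\
   v_0a_{0j}(x)+v_1a_{1j}(x)=0\ \text{ for } j=0,1\}.
\end{align*}
We call $(X,Y)$ a \emph{determinantal pair of type $(r,e,d)$}, and we
put $n=2r+3$.

\begin{lemma}\label{pair}
The varieties $X$ and $Y$ are connected projective manifolds of
dimension $n$, related by a classical flop, and in particular
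$K$-equivalent. For every connective spectrum $E$, the maps
$$E_k(X)\to E_k(A\times\PP^1),\qquad E_k(Y)\to E_k(P)$$
are isomorphisms for $k<n$.
\end{lemma}

\begin{proof}
The equations of $X$ are general sections of the very ample line
bundles $M_i\boxtimes\cO(1)$. Those of $Y$ are general sections of
$\cO_P(1)$. This bundle has $H^0(A,M_0)\oplus H^0(A,M_1)$ as its space
of sections, and it is very ample because $M_0$ and $M_1$ are. By the
theorems of Bertini and Lefschetz, $X$ and $Y$ are smooth and
connected of dimension $n$, and the pairs $(A\times\PP^1,X)$ and
$(P,Y)$ are $n$-connected. The assertion on $E_k$ follows.

Both $X$ and $Y$ map onto the hypersurface
$T=\{a_{00}a_{11}=a_{01}a_{10}\}$ of $A$. The two maps are
isomorphisms where the matrix $(a_{ij})$ has rank one, that is outside
the common zero set $Z$ of the four sections. By Bertini's theorem,
the $a_{ij}$ are part of a system of local coordinates at each point
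of $Z$. Near such a point, $T$ is the product of a manifold with a
threefold node, and $X$ and $Y$ are given by the two small resolutions
of the node. So $W=X\times_TY$ is the blow-up of $X$, and also of $Y$,
along a submanifold of codimension two, with the same exceptional
divisor. This divisor equals both $K_{W/X}$ and $K_{W/Y}$.
\end{proof}

\begin{lemma}\label{summand}
Let $E$ be a ring spectrum such that $d$ is invertible in $\pi_0E$.
Then the $E_*$-module $\widetilde E_*(\PP^{r+1})$ is a direct summand
of $E_*(P)$.
\end{lemma}

\begin{proof}
We have $P\cong F\times(\PP^1)^{r+4}$, where $F$ is the bundle
$\PP(\cO\oplus\cO(d))$ over $\PP^r$. So $E_*(F)$ is a direct summand
of $E_*(P)$. The quotient of $F$ by its section at infinity is the
Thom space $\Th(\cO(d))$. This section is a retract of $F$, hence
$\widetilde E_*(\Th(\cO(d)))$ is a direct summand of $E_*(F)$.

Finally, the $d$-th power on the fibers gives a map
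$$\PP^{r+1}=\Th(\cO(1))\longrightarrow\Th(\cO(d))$$
which multiplies the Thom class by $d$. It is an isomorphism on
homology with coefficients in $\Z[1/d]$, hence a stable equivalence
after inverting $d$.
\end{proof}

\subsection{Extension of orientations}

\begin{defi}
An \emph{$r$-orientation} of a ring spectrum $E$ is a class
$x\in\widetilde E^2(\PP^r)$ whose restriction to $\PP^1=S^2$ is the
double suspension of $1\in\pi_0E$. A \emph{complex orientation} is
such a class on $\PP^\infty$.
\end{defi}

Every ring spectrum has a $1$-orientation. If $x$ is an
$r$-orientation, then $x,x^2,\dots,x^r$ define a map
$$E\wedge\PP^r\longrightarrow\bigvee_{i=1}^r\Sigma^{2i}E,$$
where $\PP^r$ is regarded as a pointed space. By induction on the
cells, this map is an equivalence. Thus $\widetilde E^*(\PP^r)$ is
free on these powers, and $\widetilde E_*(\PP^r)$ is the dual free
module, with generators in degrees $2,4,\dots,2r$; compare
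\cite[Part II, \S2]{Ad}.

\begin{prop}\label{step}
Let $E$ be a connective ring spectrum with an $r$-orientation. Let
$(X,Y)$ be a determinantal pair of type $(r,e,d)$, with $d$ invertible
in $\pi_0E$. If $E_*(X)$ and $E_*(Y)$ are isomorphic graded
$E_*$-modules, then $E$ has an $(r+1)$-orientation.
\end{prop}

\begin{proof}
Since $E$ is connective, the elements of degree at least $n$ in a
graded $E_*$-module $Q$ form a submodule. We denote the quotient by
$Q_{<n}$. Put
$$Q=\widetilde E_*(\PP^{r+1}),\qquad G=E_*(A\times\PP^1).$$
The module $E_*(\PP^r)$ is free, and $\PP^1_+$ is stably a wedge of
two spheres. So $G$ is free, on homogeneous generators $g_\alpha$. By
the hypothesis and lemma \ref{pair}, we have
$G_{<n}\cong E_*(P)_{<n}$. Lemma \ref{summand} then gives $E_*$-linear
maps of degree zero
$$Q_{<n}\xrightarrow{\ \iota\ }G_{<n}\xrightarrow{\ \sigma\ }Q_{<n},
\qquad\sigma\iota=\mathrm{id}.$$

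The module $Q$ vanishes in degrees less than $2$, and $Q_2$ is free
over $\pi_0E$ on the class $\beta$ of $\PP^1$. For the generators of
degree $2$, write $\sigma(g_\alpha)=t_\alpha\beta$ with
$t_\alpha\in\pi_0E$. Define an $E_*$-linear form $\lambda:G\to E_*$ of
degree $-2$ by
$$\lambda(g_\alpha)=
\begin{cases}
t_\alpha&\text{if }\deg g_\alpha=2,\\
0&\text{otherwise.}
\end{cases}$$
Both $\sigma$ and $\lambda$ kill the generators of degree less than
$2$. Hence $\sigma(g)=\lambda(g)\beta$ for every $g\in G_2$, and so
$\lambda(\iota\beta)=1$.

Compose $\lambda\iota$ with the natural map
$\widetilde E_*(\PP^r)\to Q$. The result is defined and $E_*$-linear
in degrees less than $n$. As $\widetilde E_*(\PP^r)$ is free on
generators of degree at most $2r<n$, it coincides in these degrees
with the Kronecker pairing against a class
$x\in\widetilde E^2(\PP^r)$. This class takes the value $1$ on
$\PP^1$, so it is an $r$-orientation.

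It remains to extend $x$ over the top cell of $\PP^{r+1}$, which is
attached by the Hopf map $\eta:S^{2r+1}\to\PP^r$. The obstruction
$\eta^*x$ is the value of $x$ on the class
$\eta_*[S^{2r+1}]\in\widetilde E_{2r+1}(\PP^r)$. This class has degree
less than $n$, and its image in $Q$ is zero. Therefore $\eta^*x=0$,
and $x$ extends to $\PP^{r+1}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{converse}]
Apply proposition \ref{step} to determinantal pairs of type $(r,1,1)$
for $r=1,2,\dots$ By induction, $E$ has an $r$-orientation for every
$r$. The powers of an $(r+1)$-orientation restrict to generators of
$\widetilde E^*(\PP^r)$, so the maps
$\widetilde E^2(\PP^{r+1})\to\widetilde E^2(\PP^r)$ are surjective. We
can thus lift the $1$-orientation successively to a compatible family
of classes. By Milnor's exact sequence, this family comes from
$\widetilde E^2(\PP^\infty)$.
\end{proof}

Together with corollary \ref{cor-oriented}, this proves the theorem
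stated in the introduction.

\subsection{Application to Calabi--Yau manifolds}

Suppose that $2e+d=r+1$. Then $M_0\otimes M_1$ is the anticanonical
bundle of $A$. So the hypersurface $T$ and its small resolutions $X$
and $Y$ have trivial canonical bundle. By the Lefschetz theorem, $X$
and $Y$ are simply connected, and $h^{i,0}=0$ for $0<i<n$. They are
birational Calabi--Yau manifolds in the strict sense.

\begin{cor}\label{cor-CY}
Let $p$ be an odd prime and $E$ a connective $p$-local ring spectrum.
Then $E$ is complex orientable if and only if $E_*(X)\cong E_*(Y)$, as
graded $E_*$-modules, for all birational simply connected projective
Calabi--Yau manifolds $X$ and $Y$.
\end{cor}

\begin{proof}
Birational Calabi--Yau manifolds are $K$-equivalent, so the condition
is necessary by corollary \ref{cor-oriented}. Assume that it holds.
The Hopf map $S^3\to S^2$ is stably of order $2$, so $E$ has a
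$2$-orientation. For $r\ge2$, we pass from an $r$-orientation to an
$(r+1)$-orientation by proposition \ref{step}. We use the type
$(r,r/2,1)$ when $r$ is even, and the type $(r,(r-1)/2,2)$ when $r$ is
odd. We conclude as in the proof of theorem \ref{converse}.
\end{proof}

\begin{ex}\label{steenrod}
Let $p$ be any prime, and let $(X,Y)$ be a determinantal pair of type
$(p-1,e,1)$, so that $n=2p+1$. The group $H^2(X;\F_p)$ is spanned by
classes pulled back from $\PP^{p-1}$ and from projective lines. Hence
the $p$-th power, which is additive, vanishes on it.

On the other side, the bundle $F$ of lemma \ref{summand} is the
blow-up of $\PP^p$ at a point. The pull-back of the hyperplane class
of $\PP^p$ has a nonzero $p$-th power in $H^{2p}(P;\F_p)$, and
therefore in $H^{2p}(Y;\F_p)$.

So the Steenrod operation $P^1$, or $Sq^2$ if $p=2$, is zero on
$H^2(X;\F_p)$ and nonzero on $H^2(Y;\F_p)$. In particular $X$ and $Y$
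have different $p$-local stable homotopy types, and the Milnor
operations in corollary \ref{cor-groups} cannot be replaced by the
whole Steenrod algebra. For odd $p$, the choice $e=(p-1)/2$ makes $X$
and $Y$ Calabi--Yau manifolds.
\end{ex}

\end{document}
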